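# The height of a rational function on a group of finite rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Corvaja and Zannier bounded from below the height of a rational function $f$ at $S$-unit points, outside finitely many translates of subtori. We replace their bound by a uniform asymptotic formula. Let $f$ involve $N$ monomials, in any number of variables, and let $\Gamma$ be a group of algebraic points of rank $r$. For $u\in\Gamma$, the height of $f(u)$ equals the normalized height of the function $f(uX)$ up to a factor $1\pm\epsilon$, outside at most $(2/\epsilon)^{\kappa(N)(r+1)}$ translates of proper algebraic subgroups. Nothing depends on the coefficients of $f$, on its degree, or on a field of definition. The bound is optimal apart from the value of $\kappa(N)$.

AMS Classification: 11G50, 11J25.

Key words: Heights, greatest common divisors, Product Theorem, linear tori.

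## §1 Introduction

Bugeaud, Corvaja and Zannier [4] showed that $\gcd(a^n-1,b^n-1)\le\exp(\epsilon n)$ for large $n$, if the integers $a,b>1$ are multiplicatively independent. Corvaja and Zannier [5] turned this into a theorem on heights. Suppose that $f\in\overline{\mathbf Q}(X_1,X_2)$ involves the monomials $T_1,\dots,T_N$, one of which is $1$, and that $\Gamma\subset\mathbf G_m^2(\overline{\mathbf Q})$ is finitely generated. Their Main Theorem gives
$$h(f(u))\ge(1-\epsilon)\max_i h(T_i(u))\tag{1.1}$$
for all $u\in\Gamma$ outside finitely many translates of proper subtori.

Levin [15] extended the underlying g.c.d. estimate to any number of variables. Grieve and Wang [13] allowed slowly growing coefficients, and Xiao [21] treated almost $S$-units. Noubissie [18] recently bounded the number of exceptional hypersurfaces. His bound is exponential in a power of $1/\epsilon$, and depends on the degree of the number field, on $|S|$, and on the degrees and heights of the polynomials. For the *equation* $f(u)=0$, by contrast, Evertse, Schlickewei and Schmidt [11] need only the number of terms and the rank.

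This paper has two aims:

(i) *to replace (1.1) by an asymptotic formula which has no additive constant and holds on groups of finite rank, at points of small as well as large height;*

(ii) *to bound the number of exceptional translates in terms of $N$, $\epsilon$ and the rank alone, with the right dependence on the last two.*

A uniform statement needs a main term that takes the coefficients into account. Write $f=p/q$ with coprime polynomials over a number field $K$, and put
$$\hat h(f)=\sum_{v\nmid\infty}n_v\log\max\{\|p\|_v,\|q\|_v\}+\sum_{v\mid\infty}n_v\int_{\mathbf T^n}\log\max\{|p|_v,|q|_v\}.$$
Here $n_v=[K_v:\mathbf Q_v]/[K:\mathbf Q]$, the norm $\|\cdot\|_v$ is the largest absolute value of a coefficient, and the real torus $\mathbf T^n$ carries its Haar probability measure. This is the normalized height of the graph of $f$.

Our main term is $\hat h(f_u)$, where $f_u(X)=f(uX)$. For fixed $f$ in lowest terms it equals $h(T_1(u):\dots:T_N(u))+O(1)$. The rank of a group $\Gamma$ means $\dim\Gamma\otimes\mathbf Q$.

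**Theorem 1.** *For every $n$ there is an effectively computable $\kappa=\kappa(n)$ with the following property. Let $L\ge2$ be an integer, let $f\in\overline{\mathbf Q}(X_1,\dots,X_n)$ have degree at most $L$ in each variable, and let $\Gamma\subset\mathbf G_m^n(\overline{\mathbf Q})$ have finite rank $r$. There are at most $L^{\kappa(r+1)}$ sets $\{X^\chi=c\}$, with $\chi\in\mathbf Z^n$ and $0<|\chi|\le L^\kappa$, such that at every $u\in\Gamma$ outside them $f$ is regular and*
$$|h(f(u))-\hat h(f_u)|\le\hat h(f_u)/L.$$

For the function behind [4] this gives the following.

**Corollary 1.** *There is an absolute constant $\kappa$ such that, for $0<\epsilon\le1$ and $\Gamma\subset\mathbf G_m^2(\overline{\mathbf Q})$ of rank $r$, the inequality*
$$h\big((u_1-1)/(u_2-1)\big)\ge(1-\epsilon)\,h(1:u_1:u_2)$$
*holds on $\Gamma$ outside at most $(2/\epsilon)^{\kappa(r+1)}$ translates of one-dimensional subtori.*

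The degree and the number of variables can be removed from Theorem 1.

**Main Theorem.** *For every $N$ there is an effectively computable $\kappa=\kappa(N)$ with the following property. Let $T_1,\dots,T_N$ be distinct Laurent monomials in $n$ variables, and let $f=p/q$, where $p=\sum a_iT_i$ and $q=\sum b_iT_i\ne0$ have algebraic coefficients. Let $\Gamma\subset\mathbf G_m^n(\overline{\mathbf Q})$ have finite rank $r$, and let $0<\epsilon\le1$. At every $u\in\Gamma$ outside at most*
$$(2/\epsilon)^{\kappa(r+1)}$$
*translates of proper algebraic subgroups, $f$ is regular and*
$$(1-\epsilon)\,\hat h(f_u)\le h(f(u))\le(1+\epsilon)\,\hat h(f_u).\tag{1.2}$$
*If $p,q$ are coprime, and $\mathbf t(u)$ is the projective point with coordinates $a_iT_i(u)$ and $b_iT_i(u)$, then at the same points*
$$(1-\epsilon)\,h(\mathbf t(u))-N\log2\le h(f(u))\le h(\mathbf t(u))+\log N.\tag{1.3}$$

For fixed $f$ and finitely generated $\Gamma$, (1.3) and Northcott's theorem give back (1.1). If the terms $a_iT_i(u)$, $b_iT_i(u)$ are integers with greatest common divisor $g$ and largest absolute value $M$, then (1.3) gives
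$$\gcd(p(u),q(u))\le N2^N g^{1-\epsilon}M^{\epsilon}.$$

The number of exceptional translates has the correct shape, already for $N=2$.

**Theorem 2.** *Let $f=(X-1)/(X-5)$. There is an absolute constant $c>0$ such that, for $0<\epsilon\le1/10$ and infinitely many $r$, some group $\Gamma\subset\overline{\mathbf Q}^\times$ of rank $r$ has the following property. The solutions $u\in\Gamma$ of $h(f(u))<(1-\epsilon)\hat h(f_u)$ cannot be covered by fewer than $(c/\epsilon)^r$ translates of proper algebraic subgroups.*

We do not determine the best $\kappa$, and our method counts the exceptional translates without locating them. According to [16], effective forms of Vojta's conjecture for points of bounded degree were announced in December 2026. We do not use them, and our statements involve no bound on the degrees of the points or of the coefficients.

The proof runs as follows.

- Proposition 1 uses two determinant estimates to prove the formula on any small ball, outside one hypersurface. It is a quantitative counterpart of results of Zhang [23] and Yuan [22] on small points. It remains to show that exceptions occur at few scales of height.
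- Proposition 2 applies the method of Faltings and Wüstholz [12] (see also [10]) to the graph of $f$. Except at few scales, it puts an exceptional point on a hypersurface of small degree and height.
- Proposition 3 uses Dill's form [7] of Vojta's inequality to deduce that the point is then close to a subtorus.
- Proposition 4 iterates the last two steps.

Following the Product Theorem by a height bound on a moving subvariety is also the plan of Levin's recent work [16] on abelian surfaces. The use of fields of bounded root discriminant in Theorem 2 is borrowed from Bloom, Sawin, Schildkraut and Zhelezov [1].

## §2 Proofs

Throughout, $L\ge2$ is an integer and $\Gamma$ has rank at most $r$. The constants in $O(\cdot)$ are effective and, unless stated otherwise, depend only on $n$. The *degree* of a polynomial is its largest partial degree.

We work in any number field containing the numbers at hand. The absolute values $|\cdot|_v$ extend the usual ones of $\mathbf Q$, and $\sum_v$ includes the weights $n_v$. For a polynomial $F\neq0$ put $h(F)=\sum_v\log\|F\|_v$. Let $M_v(F)$ be $\|F\|_v$ at finite places and the Mahler measure at infinite places, and put $\hat h(F)=\sum_v\log M_v(F)$.

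For $x\in\mathbf G_m^n$ put $h(x)=\sum_jh(x_j)$ and $\ell_v(x)=(\log|x_j|_v)_j$. Then $\sum_v\ell_v(x)=0$, and $h(x)$ is the norm $\|\ell(x)\|=\frac12\sum_v|\ell_v(x)|_1$. For a finite set $\Delta\subset\mathbf Z^n$ put
$$h_\Delta(x)=\sum_v\max_{e\in\Delta}\langle e,\ell_v(x)\rangle .$$

To $f=p/q\ne0$, with $p,q$ coprime polynomials, we attach the irreducible polynomial $P=p-Yq$ and the union $\Delta$ of the supports of $p$ and $q$. We write $P_u=P(uX,Y)$. Jensen's formula gives $\hat h(f)=\hat h(P)\ge0$. This number is invariant under torsion translations and monomial automorphisms. If $f$ has degree at most $L$, then
$$|\hat h(f)-h(P)|\le L^{O(1)},\qquad|\hat h(f_{ux})-\hat h(f_u)|\le Lh(x),\tag{2.1}$$
$$|\hat h(f_u)-h_\Delta(u)|\le L^{O(1)}(1+h(P)),\qquad h(f(u))\le\hat h(f_u)+L^{O(1)}.\tag{2.2}$$
These follow from the usual comparison of $M_v$ with $\|\cdot\|_v$ [2, §1.6], from the triangle inequality, and from $M_v(P_x)\le M_v(P)\prod_j\max\{1,|x_j|_v\}^L$.

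A monomial system of coordinates is *$B$-bounded* if its matrix and the inverse matrix have entries at most $B$ in absolute value. A primitive lattice spanned over $\mathbf Q$ by integer vectors of size $L^{O(1)}$ is generated by part of an $L^{O(1)}$-bounded system.

A set of positive reals is *thin* if it lies in $L^{O(r+1)}$ intervals $[t,2t]$. A union of $L^{O(1)}$ thin sets is thin. So is the set of numbers within a factor $\exp(L^{O(1)})$ of a thin set.

We need four known theorems, which we state in the weakened forms used below. Heights of varieties are projective heights as in [3].

**Theorem A** (Rémond [19]). *The zeros in $\Gamma$ of a polynomial $F\ne0$ of degree at most $L$ lie in $L^{O(r+1)}$ translates of subtori contained in $\{F=0\}$.*

On each of these translates two monomials of $F$ have constant ratio. So each lies in a set $\{X^\chi=c\}$ with $0<|\chi|\le L$.

**Theorem B** (David and Philippon [6]). *If $F$ is absolutely irreducible, has degree at most $L$ and has at least three terms, then $\hat h(F)\ge L^{-O(1)}$.*

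**Theorem C** (Faltings' Product Theorem, in the explicit form of Evertse [9]). *Let $m\ge2$ and $0<\sigma\le1$. There is $\Xi\le\exp((m/\sigma)^{O(1)})$ with the following property. Let $G\ne0$ be a polynomial in $m$ blocks of $n$ variables, of total degree at most $k_i$ in the $i$-th block, where $k_i\ge\Xi k_{i+1}$. Suppose that all derivatives $\partial^\alpha G$ with $\sum|\alpha_i|/k_i\le\sigma$ vanish at $(u_1,\dots,u_m)$. Then there are irreducible $Z_i\subset\mathbf P_n$, with $u_i\in Z_i$ and $s=\sum\operatorname{codim}Z_i>0$, such that*
$$\prod\deg Z_i\le(m/\sigma)^{O(s)},\qquad\sum k_ih(Z_i)\le\Xi\Big(\sum k_i+h(G)\Big).$$

**Theorem D** (Dill [7, Theorem 1.1]). *Let $s\le n$ and $m=n+1$. There is $C_0\le L^{O(1)}$ with the following property. Let $V_1,\dots,V_m\subset\mathbf G_m^s$ be irreducible, of positive dimension and of degree at most $L$. Let $w_i\in V_i$, and let $a_i$ be positive integers. Put*
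$$\beta_a(y_1,\dots,y_m)=(y_i^{a_i}y_{i+1}^{-a_{i+1}})_{i<m}.$$
*Assume the following.*

$(*)$ *For every product $W=\prod W_i$ of irreducible subvarieties with $w_i\in W_i\subset V_i$, some $\dim W$ coordinates of $\beta_a$ define a dominant map $W\to\mathbf G_m^{\dim W}$ of degree at least $\prod a_i^{\dim W_i}$.*

*If $a_i\ge C_0a_{i+1}$ and $h(w_i)\ge C_0(1+h(V_i))$ for all $i$, then $\sum a_ih(w_i)\le C_0\,h(\beta_a(w))$.*

In the notation of [7], this is the following special case. Close up $V_i$ in $\mathbf P_1^s$, with its Segre coordinates. Let $\mathcal X$ be the closure of the graph of $\beta_a$, let $\mathcal M$ be the pull-back of $\mathcal O(1,\dots,1)$ from $\mathbf P_1^{s(m-1)}$, and let $\mathcal P=\mathcal M\otimes\mathcal N_a$. The Segre coordinates of $\beta_a$ can be written as monomials of multidegree $2a$, and $\mathcal N_a$ is generated by $2^{sm}$ monomials. So we may take $t_1=3$, $t_2=1$, $M=2^{sm}$ and $\delta_i=1$. Since $\mathcal M$ is the sum of the nef classes given by the single coordinates, $(*)$ implies the intersection hypothesis of [7] with $\theta=1$ and $\omega=0$.

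We also use two elementary lemmas.

**Lemma 1.** (a) *A subset of $\Gamma$ on which $h\le R$ is covered by at most $(1+2/\theta)^r$ balls $\{u_0x:h(x)\le\theta R\}$ with centres $u_0$ in the subset.*

(b) *Let $m$, $1/\theta$ and $\log\Xi$ be at most $L^{O(1)}$, and let $h\ge1$ on $\Sigma\subset\Gamma$. If $h(\Sigma)$ is not thin, then $\Sigma$ contains points $u_1,\dots,u_m$ with*
$$h(u_{i+1})\ge\Xi h(u_i),\qquad\Big\|\frac{\ell(u_i)}{h(u_i)}-\frac{\ell(u_j)}{h(u_j)}\Big\|\le\theta\quad\text{for all }i,j.\tag{2.3}$$

*Proof.* The vectors $\ell(u)$ span a normed space of dimension at most $r$, so (a) is the usual packing bound. The same bound splits $\Sigma$ into $(1+4/\theta)^r$ classes, in each of which the second condition of (2.3) holds. If a class contains no chain satisfying the first condition, a greedy choice covers its heights by $m$ intervals $[t,2\Xi t]$. ∎

**Lemma 2.** *Let $p,q\ne0$ be complex polynomials of degree at most $L$. The function $\log\max\{|p|,|q|\}$ differs from its mean on $\mathbf T^n$ by a function of $L^2$-norm at most $nL$.*

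*Proof.* If $|\beta|\le1$, then $\log|1-\beta z|$ has mean zero on the circle and squared norm at most $\pi^2/12<1$. Let $E_j$ denote averaging over $z_j$. Factoring a polynomial $g\neq0$ of degree at most $L$ in the variable $z_j$, we get $\|(1-E_j)\log|g|\,\|_2\le L$. Now
$$1-E_1\cdots E_n=\sum_jE_1\cdots E_{j-1}(1-E_j),$$
and the $E_j$ are contractions. So $\log|g|$ is within $nL$ of its mean in $L^2$. Apply this to $g=p-yq$ and average over $|y|=1$. ∎

The first proposition concerns points whose height is small compared with $1+\hat h(f)$.

**Proposition 1.** *Let $f\ne0$ have degree at most $L$, and put $H=\hat h(f)$. There are $C\le L^{O(1)}$ and a polynomial $F\ne0$ of degree at most $C$ such that every $x\in\mathbf G_m^n(\overline{\mathbf Q})$ with $h(x)\le(1+H)/C$ and $F(x)\ne0$ satisfies $q(x)\ne0$ and*
$$|h(f(x))-H|\le(1+H)/L.$$

*Proof.* Let $m$ be a sufficiently large power of $L$, and put $k=m^2$ and $C=m^3$. We consider only points with $q(x)\neq0$ and $h(x)\le(1+H)/C$. We show that each of the two inequalities can fail only on a hypersurface of degree $O(k)$. Then $F$ is the product of $q$ and the two equations.

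*The lower bound.* Let $\delta_j=\deg_{X_j}P$, and consider the boxes of exponents
$$A=[0,k-1]^n\times[0,m],\qquad A'=\prod_j[0,k-1-\delta_j]\times[0,m-1].$$
Among the polynomials with exponents in $A$, the multiples of $P$ form the space $U$ with basis $X^aY^bP$, $(a,b)\in A'$. Its codimension $w=|A|-|A'|$ satisfies $|A'|/(wm)\ge1-2nL/m$.

Let $h_2$ be the height of a subspace, taken with Euclidean norms at infinity. We claim that
$$h_2(U)\ge|A'|\,H.\tag{2.4}$$
At a finite place, the Plücker vector of our basis has norm $\|P\|_v^{|A'|}$, by Gauss's lemma. At an infinite place its squared norm is a Gram determinant, which equals
$$\frac1{|A'|!}\int\big|\det(z_j^\nu)_{j,\,\nu\in A'}\big|^2\prod_j|P(z_j)|_v^2\;dz_1\cdots dz_{|A'|},\qquad z_j\in\mathbf T^{n+1}.$$
The density $|\det|^2/|A'|!$ defines a probability measure invariant under simultaneous rotation of the $z_j$. Its marginals are therefore Haar measure. By Jensen's inequality the integral is at least $M_v(P)^{2|A'|}$, which proves (2.4).

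Let $\Sigma$ be the set of our points with $h(f(x))<H-(1+H)/L$. The vectors $(x^af(x)^b)_{(a,b)\in A}$, $x\in\Sigma$, lie in $U^\perp$, which has dimension $w$ and the same height as $U$ [2, §2.8]. If they span it, Hadamard's inequality and (2.4) give
$$\Big(1-\frac{2nL}m\Big)H\le\frac km\cdot\frac{1+H}C+H-\frac{1+H}L+\frac{\log|A|}{2m}.$$
This is false for our $m$. Hence some polynomial $G\notin U$ with exponents in $A$ vanishes at all the points $(x,f(x))$, $x\in\Sigma$. Then $q^mG(X,p/q)$ is nonzero and vanishes on $\Sigma$.

*The upper bound.* Put $R=k^n$ and $Q=k+mL$. Suppose that our points with $h(f(x))>H+(1+H)/L$ lie on no hypersurface of degree less than $k$. Then $R$ of them, $x_1,\dots,x_R$, satisfy $\det(x_j^a)\ne0$, where $a$ runs over $[0,k-1]^n$.

Fix a place $v$. Choose $g_j\in\{p,q\}$ with $|g_j(x_j)|_v$ maximal, and put
$$\Phi(Z_1,\dots,Z_R)=\det(Z_j^a)\prod_jg_j(Z_j)^m.$$
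Its degree is less than $Q$. If $v$ is finite, then $\|\Phi\|_v\le M_v(P)^{mR}$.

Let $v$ be infinite, and put $\psi=\log\max\{|p|_v,|q|_v\}-\log M_v(P)$. This function has mean zero on $\mathbf T^n$. For $t\in\mathbf T^n$, let $\Lambda_t$ be the translate by $t$ of the group of $Q$-torsion points. By Fourier inversion, $\|\Phi\|_v$ is at most the maximum of $|\Phi|_v$ on $\Lambda_t^R$. Moreover $\Phi$ vanishes unless its $R$ arguments are distinct. For any $R$-element subset $J\subset\Lambda_t$,
$$\sum_J\psi\le\sum_{\Lambda_t}\psi+\Big((Q^n-R)\sum_{\Lambda_t}\psi^2\Big)^{1/2}.$$
By Lemma 2, the mean over $t$ of the right side is at most $nL\sqrt{(Q^n-R)Q^n}=O(RL^{3/2}m^{-1/2})$. A suitable $t$ therefore gives
$$\log\|\Phi\|_v\le mR\log M_v(P)+\log R!+O(RL^{3/2}m^{1/2}).$$

Now bound $|\Phi(x_1,\dots,x_R)|_v$ through the coefficients of $\Phi$, of which there are at most $Q^{nR}$, and sum over $v$. The determinant disappears by the product formula. Dividing by $mR$, we obtain
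$$\frac1R\sum_jh(f(x_j))\le H+\frac Qm\cdot\frac{1+H}C+O(L^{3/2}m^{-1/2}).$$
This contradicts the choice of the $x_j$. ∎

We turn to points of large height. In the next statement the function may vary with the point.

**Proposition 2.** *There is $D\le L^{O(1)}$ with the following property. Fix $\Delta\subset[0,L]^n$ and $\Omega\ge1$. Let $\Sigma$ be the set of $u\in\Gamma$ such that*

(i) *$u$ is not a zero of any nonzero polynomial of degree at most $D$ and height at most $h(u)/\Omega$;*

(ii) *there are nonzero coprime polynomials $p,q$, whose supports have union $\Delta$, with $q(u)\ne0$ and*
$$h(u)\ge\Omega\exp(D)(1+h(P)),\qquad h(p(u)/q(u))\le h_\Delta(u)-h(u)/L.$$

*Then $h(\Sigma)$ is thin, with an implied constant independent of $\Omega$.*

*Proof.* Put $k=8nL^3$, $\theta=1/(24kL)$ and $\lambda=k\sqrt{2nm|\Delta|}$, where $m\le L^{O(1)}$ is so large that
$$2\lambda+2L+1\le m/(4L).\tag{2.5}$$
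Let $\Xi$ be given by Theorem C for $m$ and $\sigma=1/(n(k+L))$. The number $D$ is a large power of $L$, chosen after these parameters.

By Lemma 1 it suffices to exclude points $u_1,\dots,u_m\in\Sigma$ satisfying (2.3) with $2\Xi$ in place of $\Xi$. Let $p_i,q_i,P_i$ belong to $u_i$. Put $h_i=h(u_i)$ and $d_i=\lfloor T/h_i\rfloor$, where $T\to\infty$ while everything else is fixed. By (ii),
$$\sum_id_i(1+h(P_i))\le\eta T,\qquad\text{where }\eta=m\exp(-D)/\Omega.\tag{2.6}$$

*Step 1: bases attached to the vertices.* Let $\delta_j$ be the largest $j$-th coordinate on $\Delta$, and put
$$A_i=[0,kd_i]^n\times[0,d_i],\qquad A_i'=\prod_j[0,kd_i-\delta_j]\times[0,d_i-1].$$
Let $W_i$ be the span of the polynomials
$$X^ap_i^{\,b}q_i^{\,d_i-b},\qquad(a,b)\in A_i.\tag{2.7}$$
The linear relations among them correspond to the multiples of $P_i$ with exponents in $A_i$. Hence $\dim W_i=|A_i|-|A_i'|$, and
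$$\rho_i:=\frac{|A_i'|}{\dim W_i}\sim\rho\,d_i,\qquad\rho=\Big(1+\frac1k\sum_j\delta_j\Big)^{-1}\ge1-\frac1{8L^2}.$$

Let $e$ be a vertex of the convex hull of $\Delta$, and choose an exponent $e^*$ of $P_i$ lying above $e$. Then $e^*$ is a vertex of the Newton polytope of $P_i$. By considering leading terms, every nonzero multiple of $P_i$ with exponents in $A_i$ has an exponent in $A_i'+e^*$. So the polynomials (2.7) indexed by $I_{i,e}=A_i\setminus(A_i'+e^*)$ form a basis of $W_i$. The mean of $a$ over $I_{i,e}$ has the form $\bar a_i-\rho_ie$, with $\bar a_i$ independent of $e$.

*Step 2: the auxiliary polynomial.* Put $W=\bigotimes W_i$, a space of polynomials in $m$ blocks of variables. For each vertex $e$ it has a basis indexed by $\prod_iI_{i,e}$. Call an element of this basis *balanced* if
$$\Big|\sum_ih_i(a_i-\bar a_i+\rho_ie)\Big|_\infty\le\lambda T.$$
The coordinates of $h_ia_i/T$ lie in $[0,k]$. By Chebyshev's inequality, the proportion of unbalanced elements is at most $nmk^2/\lambda^2=1/(2|\Delta|)$. Hence the polynomials which, for every $e$, are combinations of balanced elements form a space of dimension at least $\frac12\dim W$.

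Take as unknowns the coefficients of all these combinations, and require that they give the same polynomial. There are at most $|\Delta|\dim W$ unknowns. Each equation has height at most $\sum d_i(h(P_i)+O(\log L))$, and $\log\dim W=o(T)$. Siegel's lemma [2, §2.9] and (2.6) give a nonzero solution $\mathbf c$, with common value $G\ne0$, such that for large $T$
$$h(\mathbf c),\ h(G)\le L^{O(1)}\eta T.\tag{2.8}$$

*Step 3: nonvanishing.* We claim that the expansion of $G(u_1(1+Z_1),\dots,u_m(1+Z_m))$ has a nonzero coefficient $\gamma$ at some $Z^\alpha$ with $\sum|\alpha_i|/d_i\le1$.

Otherwise Theorem C applies with $k_i=n(k+L)d_i$. At least $s/n$ of the resulting varieties are proper. So one of the proper ones, say the $i$-th, has degree $L^{O(1)}$. By (2.6) and (2.8) its height is at most $\Xi L^{O(1)}\eta h_i$. Specializing its Chow form, we obtain a hypersurface through $u_i$ of degree $L^{O(1)}$ and height at most $L^{O(1)}(1+\Xi\eta h_i)$. Since $h_i\ge\Omega\exp(D)$, this contradicts (i) if $D$ is large.

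*Step 4: the product formula.* Put $\omega_v=\ell_v(u_1)/h_1$ and write $\ell_v(u_i)=h_i(\omega_v+\vartheta_{i,v})$. Then
$$\sum_v\omega_v=0,\qquad\sum_v|\omega_v|_1=2,\qquad\sum_v|\vartheta_{i,v}|_1\le2\theta.$$
Put $\tau=h_\Delta(u_1)/h_1$. Then $\tau\le L$ and $h_\Delta(u_i)/h_i\le\tau+L\theta$.

At the place $v$, expand $G$ in the basis attached to a vertex $e_v$ maximizing $\langle e,\omega_v\rangle$. For a balanced element, $\sum_i\log|u_i^{a_i}|_v$ is at most
$$\Theta_v:=\Big\langle\sum_ih_i\bar a_i,\omega_v\Big\rangle-\Big(\sum_ih_i\rho_i\Big)\langle e_v,\omega_v\rangle+\lambda T|\omega_v|_1+kT\sum_i|\vartheta_{i,v}|_1 .$$
Since $\sum_v\langle e_v,\omega_v\rangle=\tau$, we have
$$\sum_v\Theta_v\le(-\rho m\tau+2\lambda+2km\theta)T+o(T).\tag{2.9}$$

Put $\mu_{i,v}=\max\{|p_i(u_i)|_v,|q_i(u_i)|_v\}$ and $\nu_{i,v}=\|(P_i)_{u_i}\|_v$. In the coefficient of $Z_i^{\alpha_i}$ in the expansion of (2.7), at most $|\alpha_i|$ of the $d_i$ factors $p_i,q_i$ contribute a nonconstant term. At finite places $\mu_{i,v}\le\nu_{i,v}$, and therefore
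$$\log|\gamma|_v\le\log\|\mathbf c\|_v+\Theta_v+\sum_i\big((d_i-|\alpha_i|)\log\mu_{i,v}+|\alpha_i|\log\nu_{i,v}\big).$$
At infinite places the same holds after adding $L^{O(1)}\sum d_i+o(T)$.

By (ii), $\sum_v\log\mu_{i,v}$ lies between $0$ and $h_i(\tau+L\theta-1/L)$. Also $\sum_v\log\nu_{i,v}\le h(P_i)+Lh_i\le2Lh_i$. For large $D$, the contributions of $\mathbf c$ and of the extra archimedean terms total at most $T+o(T)$. Sum over $v$, use (2.9), divide by $T$ and let $T\to\infty$. We get
$$0\le m\big((1-\rho)\tau+(L+2k)\theta-1/L\big)+2\lambda+2L+1 .$$
Both $(1-\rho)\tau$ and $(L+2k)\theta$ are at most $1/(8L)$. This contradicts (2.5). ∎

Next we treat the points that violate condition (i).

**Proposition 3.** *There are $C\le L^{O(1)}$ and a thin set $\mathcal T$ with the following property. If $u\in\Gamma$ is a zero of any polynomial $F\ne0$ of degree at most $L$, then some primitive $\chi\in\mathbf Z^n$ with $|\chi|\le C$ satisfies*
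$$h(u^\chi)\le C(1+h(F))\qquad\text{or}\qquad h(u^\chi)\in\mathcal T.$$

*Proof.* Let $J$ be a maximal subtorus such that $F$ vanishes on $uJ$. Group the terms of $F$ according to the characters they induce on $J$. Each group vanishes at $u$. By maximality, $J$ is the identity component of the subgroup on which the monomials within each group agree. So, in $L^{O(1)}$-bounded coordinates, $J=\{X_1=\dots=X_s=1\}$ with $s\ge1$.

Let $w$ consist of the first $s$ coordinates of $u$. Regard $F$ as a Laurent polynomial in $X_{s+1},\dots,X_n$. Its coefficients vanish at $w$. Let $V\subset\mathbf G_m^s$ be an irreducible component through $w$ of their common zeros. The geometric and arithmetic Bézout theorems [3] give
$$\deg V\le L^{O(1)},\qquad h(V)\le L^{O(1)}(1+h(F)).$$
By the maximality of $J$, no translate of a positive-dimensional subtorus passes through $w$ inside $V$.

Let $C_0$ be the constant of Theorem D for this degree bound. If $V$ is a point, or if $h(w)<C_0(1+h(V))$, any coordinate of $w$ gives the first alternative. There are only $L^{O(1)}$ choices of the coordinates and of $s$. It suffices to show, for each choice, that the remaining $w$ have a thin set of heights. The coordinate of $w$ of largest height then gives the second alternative.

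By Lemma 1 it suffices to exclude $m=n+1$ such points $w_i\in V_i$ satisfying (2.3) with $\Xi=2C_0$ and $\theta=1/(2C_0)$. Put $a_i=\lfloor T/h(w_i)\rfloor$. As $T\to\infty$,
$$\sum a_ih(w_i)=mT+o(T),\qquad h(\beta_a(w))\le m\theta T+o(T).$$
This contradicts Theorem D, once $(*)$ is verified.

Let $W=\prod W_i$ be as in $(*)$, and let $\beta_1$ be the map with all $a_i=1$. The kernel of the differential of $\beta_1$ at a smooth point $(y_i)$ of $W$ is the intersection of the tangent spaces $T_{y_i}W_i$, translated to the origin. No nonzero invariant vector field is everywhere tangent to $W_i$, since $W_i$ would then be stable under a positive-dimensional subtorus. So the $y_i$ can be chosen successively so that the intersection drops in dimension until it is zero. Hence some $\dim W$ coordinates of $\beta_1$ give a homomorphism $\phi$ which is dominant on $W$.

By Sturmfels and Tevelev [20, Theorem 1.1], the degree of $\phi|_W$ is
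$$\sum_\sigma m_\sigma\,[\mathbf Z^{\dim W}:\phi(N_\sigma)].$$
Here $\sigma$ runs over the maximal cones of the tropical variety of $W$ whose image contains a fixed generic point, $m_\sigma$ is the multiplicity, and $N_\sigma$ is the lattice of integer points in the span of $\sigma$. The cones may be taken to be products of cones belonging to the $W_i$. The map $(y_i)\mapsto(y_i^{a_i})$ preserves each such cone, and sends $N_\sigma$ onto a sublattice of index $\prod a_i^{\dim W_i}$. So the same coordinates of $\beta_a$ give a dominant map of degree $\deg(\phi|_W)\prod a_i^{\dim W_i}$. This proves $(*)$. ∎

The last two propositions combine as follows.

**Proposition 4.** *Let $f\ne0$ have degree at most $L$. There are a polynomial $E\ne0$ of degree $L^{O(1)}$, a thin set $\mathcal T$ and a number $\Omega_0\le\exp(L^{O(1)})$ such that every $u\in\Gamma$ with*
$$E(u)\ne0,\qquad h(u)\notin\mathcal T,\qquad h(u)\ge\Omega_0(1+h(P))$$
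*satisfies $q(u)\ne0$ and $h(f(u))>h_\Delta(u)-h(u)/L$.*

*Proof.* We use integers $1=B_0\le\dots\le B_n\le L^{O(1)}$, where $B_{j+1}$ is determined below from $B_j$ and $L$ alone. We then put $\Omega_n=\exp(L^c)$ and $\Omega_j=\Omega_{j+1}^3$, with $c$ large in terms of $n$.

Consider $j<n$ and a $B_j$-bounded system $(X',X'')$, where $X''$ consists of $j$ variables. After multiplication by a common monomial, $p$ and $q$ are coprime polynomials in these coordinates, of degree at most $L'=2nLB_j$. Form their resultants with respect to each variable of $X'$ that occurs in both. Regard $p$, $q$ and these resultants as polynomials in $X'$, and multiply together all their nonzero coefficients. Let $E$ be the product of $q$ and all the polynomials so obtained, as $j$ and the system vary, written in the original variables and cleared of denominators.

If $E(u)\ne0$ and $u=(u',u'')$, then $p'=p(X',u'')$ and $q'=q(X',u'')$ are nonzero and coprime. The union $\Delta'$ of their supports is the projection of the support in the new coordinates. In particular $\Delta'$ does not depend on $u$.

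Suppose that $E(u)\ne0$, that $h(u)\ge\Omega_0(1+h(P))$, and that $h(f(u))\le h_\Delta(u)-h(u)/L$. We must show that $h(u)$ lies in a thin set independent of $u$.

Take the largest $j\le n$ for which some $B_j$-bounded system has $h(u'')\le h(u)/\Omega_j$, with $j$ variables in $X''$. The value $j=0$ qualifies, and $j=n$ does not. We have
$$\frac{h(u)}{2nB_j}\le h(u')\le nB_jh(u),\qquad h_{\Delta'}(u')\ge h_\Delta(u)-L'h(u'').$$
Putting $P'=p'-Yq'$, we deduce
$$h(p'(u')/q'(u'))\le h_{\Delta'}(u')-h(u')/L',\qquad1+h(P')\le L^{O(1)}h(u')/\Omega_j .$$
So $u'$ satisfies condition (ii) of Proposition 2 for $L'$, $\Delta'$, the projection of $\Gamma$, and $\Omega=\Omega_{j+1}^2$. Unless $h(u)$ lies in a thin set, $u'$ is therefore a zero of a nonzero polynomial of degree at most $D$ and height at most $h(u')/\Omega_{j+1}^2$.

Apply Proposition 3 with $D$ in place of $L$. It gives a primitive $\chi$ of size $L^{O(1)}$, with a bound independent of the $\Omega$'s. In its first alternative,
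$$h(u'^\chi)\le h(u)/(2\Omega_{j+1}).\tag{2.10}$$
In its second alternative, either (2.10) holds, or $h(u)$ is within a factor $\exp(L^{O(1)})$ of the thin set containing $h(u'^\chi)$.

Now (2.10) is impossible. Indeed, complete $\chi$ to a bounded basis, and move the variable $X'^\chi$ into $X''$. The new system is $B_{j+1}$-bounded for a suitable $B_{j+1}\le L^{O(1)}$, and this defines $B_{j+1}$. Its last $j+1$ coordinates have height at most $h(u)/(2\Omega_{j+1})+h(u)/\Omega_j\le h(u)/\Omega_{j+1}$. This contradicts the choice of $j$.

Thus $h(u)$ lies in one of $L^{O(1)}$ thin sets, and we let $\mathcal T$ be their union. ∎

**Proof of Theorem 1.** If $f$ is a constant times a monomial, then $h(f(u))=\hat h(f_u)$ for all $u$. Otherwise $P_u$ has at least three terms, and Theorem B gives $\hat h(f_u)\ge L^{-O(1)}$. Since $L$ may be replaced by a fixed power of itself, it suffices to prove
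$$|h(f(u))-\hat h(f_u)|\le(1+\hat h(f_u))/L.\tag{2.11}$$

After an $L^{O(1)}$-bounded change of coordinates and the removal of unused variables, we may assume that $\Delta$ lies in no affine hyperplane. Cramer's rule then gives $h(u)\le L^{O(1)}h_\Delta(u)$. Translating by an element of $\Gamma$, we may also assume that $\hat h(f)\le1+\hat h(f_u)$ for all $u\in\Gamma$. Put $H_0=1+h(P)$. From (2.1) and (2.2) we obtain
$$H_0+h(u)\le L^{O(1)}(1+\hat h(f_u))\qquad\text{for all }u\in\Gamma.\tag{2.12}$$

Apply Proposition 4 with a large power $L^c$ in place of $L$. By (2.2), if $E(u)\ne0$, $h(u)\notin\mathcal T$ and $h(u)\ge\exp(L^{O(1)})H_0$, then
$$|h(f(u))-\hat h(f_u)|\le2h(u)/L^c .$$
By (2.12), this implies (2.11). For all other $u\in\Gamma$ with $E(u)\ne0$, the number $H_0+h(u)$ lies in a thin set.

Consider the $u\in\Gamma$ with $t\le H_0+h(u)\le2t$, for a given $t$. By Lemma 1, they are covered by $L^{O(r)}$ balls of radius $t/L^{c'}$ centred at some of them, where $c'$ is a large constant. Let $u=u_0x$ lie in such a ball. By (2.12) and (2.1),
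$$|\hat h(f_u)-\hat h(f_{u_0})|\le(1+\hat h(f_u))/(2L),$$
and $x$ satisfies the height condition of Proposition 1 for $f_{u_0}$, with $4L$ in place of $L$. Hence (2.11) holds on the ball outside one hypersurface of degree $L^{O(1)}$.

Altogether, $f$ is regular and (2.11) holds on $\Gamma$ outside $L^{O(r+1)}$ hypersurfaces of degree $L^{O(1)}$. Applying Theorem A to each of them completes the proof. ∎

**Proof of Corollary 1.** Take $f=(X_1-1)/(X_2-1)$ and $L=\lceil2/\epsilon\rceil$. The Mahler measure of $u_jX_j-1$ is $\max\{1,|u_j|\}$, so $\hat h(f_u)\ge h(1:u_1:u_2)$. Each set $\{X^\chi=c\}$ in Theorem 1 is a union of at most $L^\kappa$ translates of a one-dimensional subtorus. ∎

**Proof of the Main Theorem.** Here the implied constants depend only on $N$. Let $\kappa$ be admissible in Theorem 1 for all dimensions up to $N$. We may assume that $\Gamma$ contains all torsion points.

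Consider representations $f=g\circ\psi$ of the following kind. The map $\psi:\mathbf G_m^n\to\mathbf G_m^s$ is a homomorphism, and $g$ is a quotient of two polynomials of degree at most $L$, whose denominator does not vanish identically on the image of $\psi$. We start with $s=N$, $\psi=(T_1,\dots,T_N)$, $g$ a quotient of linear forms, and $L=\lceil3/\epsilon\rceil$.

Suppose that a character $\chi$ with $0<|\chi|\le L^\kappa$ is trivial on the image of $\psi$. The image is connected, so we may take $\chi$ primitive. Restricting $g$ to its kernel, in bounded coordinates, lowers $s$ by one and replaces $L$ by a larger number of size $L^{O(1)}$. After at most $N$ steps no such character is left, and $3/\epsilon\le L\le(2/\epsilon)^{O(1)}$. If $s=0$, then $f$ is constant and there is nothing to prove.

Apply Theorem 1 to $g$ and $\psi(\Gamma)$. By construction, each exceptional set pulls back to the empty set or to a translate of a *proper* algebraic subgroup of $\mathbf G_m^n$. Let $\mathcal Z$ be the union of these translates, and put $H(u)=\hat h(g_{\psi(u)})$. At every $u\in\Gamma\setminus\mathcal Z$, the function $f$ is regular and
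$$|h(f(u))-H(u)|\le H(u)/L.\tag{2.13}$$

It remains to compare $H(u)$ with $\hat h(f_u)$. Fix $u\in\Gamma$. Apply Theorem 1 to $f_u$ and the torsion group, with an arbitrarily large parameter. Since torsion points are Zariski dense, there are torsion points $\zeta$ with $u\zeta\notin\mathcal Z$ and $h(f(u\zeta))$ arbitrarily close to $\hat h(f_u)$. As $H(u\zeta)=H(u)$, inequality (2.13) yields $|\hat h(f_u)-H(u)|\le H(u)/L$. Hence, outside $\mathcal Z$,
$$|h(f(u))-\hat h(f_u)|\le\frac2{L-1}\,\hat h(f_u)\le\epsilon\,\hat h(f_u).$$
This is (1.2).

Finally, a polynomial $F$ with at most $N$ terms satisfies $M_v(F)\ge2^{-N}\|F\|_v$ at infinite places [8]. For coprime $p,q$ this gives $\hat h(f_u)\ge h(\mathbf t(u))-N\log2$, and so the lower bound in (1.3). The upper bound is the triangle inequality. ∎

**Proof of Theorem 2.** There are totally real fields $K$ of unbounded degree $r+1$ and bounded root discriminant [17]. Their regulators satisfy $R_K\le C^{r+1}$ with an absolute constant $C$ [14, Ch. XVI, §1]. Let $\Gamma$ be the group of units $u\equiv1\pmod4$ of $K$. It has rank $r$.

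Map $\Gamma$ to $\mathbf R^r$ by the logarithms of the absolute values of $r$ conjugates. The image is a lattice of covolume at most $(4C)^{r+1}$. Put $B=1/(2\epsilon)$. Some translate of $[0,B]^r$ contains at least $B^r(4C)^{-r-1}$ lattice points. Subtracting one of them from all, we obtain at least $(c/\epsilon)^r$ elements of $\Gamma$ of height at most $B$, no two differing by a root of unity. A translate of a proper algebraic subgroup of $\mathbf G_m$ contains at most one of them.

For such a unit $u$, the finite places contribute nothing to $\hat h(f_u)$. Hence
$$\sum_{v\mid\infty}\log\max\{|u|_v,5\}\le\hat h(f_u)\le\sum_{v\mid\infty}\log(|u|_v+5)\le B+\log6 .$$
Since $4$ divides both $u-1$ and $u-5$,
$$h(f(u))\le\sum_{v\mid\infty}\log(|u|_v+5)-\log4\le\hat h(f_u)-\log2 .$$
Finally $\epsilon\hat h(f_u)\le\frac12+\frac1{10}\log6<\log2$. So each of these units satisfies $h(f(u))<(1-\epsilon)\hat h(f_u)$. ∎
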